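\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Recognizing the $f$-Vectors of Triangulated Balls is NP-Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in each fixed dimension at least eleven it is NP-hard to decide whether an integer vector is the $f$-vector of a triangulated ball.
Unless $\mathrm{P}=\mathrm{NP}$, balls of these dimensions therefore have no efficiently checkable analogue of the $g$-theorem.
The proof combines a new algebraic obstruction with a construction of balls by bistellar flips.
We also show that the known conditions, which characterize the $f$-vectors of balls through dimension six, are insufficient in every higher dimension.
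\end{abstract}

\section{Introduction}

The face numbers of triangulated spheres are completely understood.
The $g$-theorem describes them by a short list of equations and inequalities.
It was proved for simplicial polytopes by Billera and Lee \cite{BL1} and Stanley \cite{Stanley}, and was extended to spheres by Adiprasito \cite{Adiprasito} and by Papadakis and Petrotou \cite{PP}.
This paper concerns the corresponding problem for balls.

Billera and Lee \cite{BL2} derived necessary conditions for balls from the conditions for spheres and conjectured that they are sufficient.
This is true in dimensions three and four \cite{LS,Kolins}.
Kolins \cite{Kolins} disproved the conjecture in every higher dimension, constructed a large family of balls, and proposed a corrected characterization in dimension five.
Grisales G\'omez, Murai and Novik \cite{GMN} recently found further necessary conditions.
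With these they proved Kolins' conjecture and settled dimension six as well.
It is natural to hope that adding enough conditions of this kind will lead to a characterization in all dimensions.

We show that this cannot happen unless $\mathrm{P}=\mathrm{NP}$.
Fix a dimension that is at least eleven.
We write down a vector whose entries are polynomials in three integers $\alpha,\beta,\gamma$, and we prove that it is the $h$-vector of a ball exactly when the congruence $\xi^2\equiv\alpha \pmod \beta$ has a solution with $1\le \xi\le\gamma$.
Deciding whether such a solution exists is NP-complete \cite{MA}.
Hence recognizing the $f$-vectors of balls of the fixed dimension is NP-hard (Theorem \ref{T:main}).
This holds equally for PL balls, triangulated balls and homology balls.
For spheres, and for balls of dimension at most six, the same problem can be solved in polynomial time.
We do not determine its complexity in dimensions seven through ten, although we show that the conditions of \cite{BL2,GMN} are insufficient there too.

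The study of $f$-vectors through computational complexity was proposed by Nevo \cite{Nevo1}, who conjectured that recognizing the $f$-vectors of general $d$-polytopes is NP-hard for each fixed $d\ge4$ \cite[Conjecture 5.1]{Nevo2}.
Hardness for flag $f$-vectors of balanced polytopes is the subject of \cite{Balanced}.

The paper is organized as follows.
Section \ref{S:Background} collects background material and section \ref{S:Known} recalls the known necessary conditions.
In section \ref{S:nec} we develop the obstruction and show that a ball with our $h$-vector yields a solution of the congruence.
In section \ref{S:Const} we build a ball from a solution.
Section \ref{S:Sum} contains the main theorem and the remaining questions.

\section{Notation and Background}\label{S:Background}

General references for this section are \cite{BH,StanleyCCA}.

Let $\Delta$ be a $(d-1)$-dimensional simplicial complex with $f_i$ faces of dimension $i$.
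Its \emph{$h$-vector} is defined by
$$h(\Delta,t)=\sum_{i=0}^d h_it^i=\sum_{i=0}^d f_{i-1}t^i(1-t)^{d-i},$$
and $g_i(\Delta):=h_i-h_{i-1}$.
The $f$-vector and the $h$-vector determine each other by integer linear maps.

Homology is taken with integer coefficients.
A pure complex $\Delta$ is a \emph{homology sphere} if the link of each face $F$, including the empty face, has the homology of a $(d-1-|F|)$-sphere.
It is a \emph{homology ball} if each link either has this homology or is acyclic, and the faces with acyclic link form a homology $(d-2)$-sphere $\partial\Delta$.
Every triangulated ball is a homology ball.
If $\Delta$ is a homology ball and $v$ is a new vertex, then $\Delta\cup(v*\partial\Delta)$ is a homology sphere.
Moreover, by \cite{Macdonald} and \cite[Theorem 3.1]{NS},
\begin{equation}\label{E:DS}
h_j(\Delta)-h_{d-j}(\Delta)=g_j(\partial\Delta).
\end{equation}

Let $\Delta$ be a PL $(d-1)$-ball, let $\sigma$ be a set of size $d+1$, and let $\rho$ be a non-empty proper subset of $\sigma$.
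Suppose that $\rho\notin\Delta$ and that $\sigma\setminus\{v\}\in\Delta$ for every $v\in\rho$.
The link of $\sigma\setminus\rho$ then contains the boundary of $\rho$, which is a sphere of full dimension, so the two are equal.
The \emph{bistellar flip} replaces the facets $\sigma\setminus\{v\}$ with $v\in\rho$ by those with $v\in\sigma\setminus\rho$.
The result is again a PL ball.
The removed and inserted subcomplexes have $h$-polynomials $1+t+\dots+t^{|\rho|-1}$ and $1+t+\dots+t^{d-|\rho|}$, so the flip adds
\begin{equation}\label{E:flip}
\frac{t^{|\rho|}-t^{d+1-|\rho|}}{1-t}
\end{equation}
to $h(\Delta,t)$.

Throughout, $k$ is an infinite field of characteristic two and all ideals are homogeneous.
The face ring $k[\Delta]$ of a homology ball or sphere is Cohen-Macaulay, so its quotient by $d$ generic linear forms has Hilbert function $h_j(\Delta)$.
We use the following consequence of the hard Lefschetz theorem for homology spheres; see \cite{PP} and \cite[Theorem 1.2]{KX}.

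\begin{thm}\label{T:Lef}
Let $\Sigma$ be a homology $(d-1)$-sphere and let $\theta_1,\dots,\theta_d,\ell$ be generic linear forms.
Then multiplication by $\ell$ is injective on $(k[\Sigma]/(\theta_1,\dots,\theta_d))_j$ for $j<d/2$.
\end{thm}

An \emph{$M$-vector} is an initial segment of the Hilbert function of a quotient of a polynomial ring by a proper ideal.
A \emph{lex ideal} of $k[z_1,\dots,z_n]$ is an ideal spanned in each degree by the lexicographically first monomials, where $z_1$ is the first variable.
The next two facts are due to Macaulay and Gotzmann \cite[Sections 4.2 and 4.3]{BH}.

\begin{thm}\label{T:MG}
Every ideal has the same Hilbert function as a lex ideal.
If $X^*$ is a lex ideal generated in degrees at most $r$, and an ideal $X$ has the same Hilbert function as $X^*$ through degree $r+1$, then the ideal generated by $X_{\le r}$ has the same Hilbert function as $X^*$ in all degrees.
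\end{thm}

Finally we record the theorem of Manders and Adleman \cite{MA}; see also \cite[Problem AN1]{GJ}.
Integers are always written in binary.

\begin{thm}\label{T:MA}
Given integers $0\le\alpha<\beta$ and $\gamma\ge1$, it is NP-complete to decide whether there is an integer $\xi$ with
\begin{equation}\label{E:cong}
\xi^2\equiv\alpha \pmod\beta,\qquad 1\le\xi\le\gamma.
\end{equation}
\end{thm}

\section{Known Necessary Conditions on the $h$-vectors of Homology Balls}\label{S:Known}

Let $(h_0,\dots,h_d)$ be the $h$-vector of a triangulated $(d-1)$-ball and set $h_i=0$ for $i>d$.
The \emph{Billera-Lee conditions} \cite{BL2} say that
$$G^{[s]}:=(h_i-h_{d+s-i})_{0\le i\le\lfloor (d+s-1)/2\rfloor}$$
is an $M$-vector for $0\le s\le d+1$.
Grisales G\'omez, Murai and Novik \cite{GMN} prove that if $d\ge6$ and $h_2>0$, then there is an integer $m\ge0$ for which
\begin{equation}\label{E:GMN}
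(1,\,h_1-m-1,\,h_2-h_1+m,\,\max\{h_3-h_2,0\})\quad\text{and}\quad G^{[0]}-(0,m,0,\dots,0)
\end{equation}
are both $M$-vectors.
Together these conditions characterize the $h$-vectors of balls for $d=6$ and $d=7$.

We need the algebraic fact that underlies these conditions.
It is essentially known: see \cite[Section 6]{Swartz} and \cite[Section 3]{GMN}, where the same dimension count is used.

\begin{lemma}\label{L:omega}
Let $(h_0,\dots,h_d)$ be the $h$-vector of a homology $(d-1)$-ball $\Delta$ and let $S$ be a polynomial ring in $h_1$ variables.
There are ideals $I\subseteq J$ of $S$ and a linear form $\ell$ such that
$$\dim(S/I)_j=h_j,\qquad \dim(J/I)_j=h_{d-j}\qquad (j\le d/2),$$
and $\ell:(J/I)_j\to(J/I)_{j+1}$ is injective whenever $j+1\le d/2$.
\end{lemma}

\begin{proof}
Let $\Sigma=\Delta\cup(v*\partial\Delta)$ and choose generic linear forms $\Theta=(\theta_1,\dots,\theta_d)$ and $\ell$.
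Let $\Omega$ be the module spanned by the monomials supported on interior faces of $\Delta$.
It is the kernel of $k[\Sigma]\to k[v*\partial\Delta]$ and also the kernel of $k[\Delta]\to k[\partial\Delta]$.

Since $\Theta$ is a regular sequence on $k[v*\partial\Delta]$, the module $\Omega/\Theta\Omega$ embeds in $k[\Sigma]/(\Theta)$.
By Theorem \ref{T:Lef}, $\ell$ is injective on it in degrees less than $d/2$.
We have $h_j(\Sigma)=h_j+h_{j-1}(\partial\Delta)$, so (\ref{E:DS}) gives
$$\dim(\Omega/\Theta\Omega)_j=h_j(\Sigma)-h_j(\partial\Delta)=h_j-g_j(\partial\Delta)=h_{d-j}.$$

The cokernel of the map $\Omega/\Theta\Omega\to k[\Delta]/(\Theta)$ is $k[\partial\Delta]/(\Theta)$.
Apply Theorem \ref{T:Lef} to $\partial\Delta$, with $\theta_d$ as the last linear form.
It shows that this cokernel has dimension $g_j(\partial\Delta)$ in each degree $j\le d/2$.
Hence the map is injective in these degrees.
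Now write $k[\Delta]/(\Theta)=S/I$ and let $J/I$ be the image of the map.
\end{proof}

\section{A New Obstruction}\label{S:nec}

Our method is to write $I$ as an intersection of two ideals.
For suitable $h$-vectors each of the two has a rigid form.
The rest of the $h$-vector then imposes equations on their relative position.

\subsection{Splitting the Ideal}

\begin{thm}\label{T:split}
Let $(h_0,\dots,h_d)$ be the $h$-vector of a homology $(d-1)$-ball, and suppose that $h_r=h_{d-r}$ for some $r$ with $r+1\le d/2$.
Then there are ideals $J,P$ and a linear form $\ell$ in a polynomial ring $S$ with $h_1$ variables such that
$$h_j=\dim(S/(J\cap P))_j,\qquad h_{d-j}=\dim(J/(J\cap P))_j\qquad(j\le r+1),$$
and $\ell$ is injective on $(S/P)_j$ for $j\le r$.
Moreover $\dim(S/P)_j=h_j$ for $j=r,r+1$.
\end{thm}

\begin{proof}
Take $I,J,\ell$ from Lemma \ref{L:omega}.
The hypothesis says that $J_r=S_r$, so $\ell$ is injective on $(S/I)_r$.
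Define
$$P_j:=\{f\in S_j:\ell^{r-j}f\in I\}\quad(j\le r),\qquad P_j:=I_j\quad(j>r).$$
If $j<r$, $f\in P_j$ and $x\in S_1$, then $\ell\cdot\ell^{r-j-1}xf\in I$.
Injectivity in degree $r$ gives $\ell^{r-j-1}xf\in I$, so $xf\in P_{j+1}$.
Since $P_r=I_r$, it follows that $P$ is an ideal and that $\ell$ is injective on $(S/P)_j$ for all $j\le r$.
Finally, the injectivity of $\ell$ on $J/I$ in degrees less than $r$ shows that $J\cap P=I$.
\end{proof}

\subsection{Critical Ideals}

Let $S=k[z_1,\dots,z_n]$.
Take proper subspaces $U_1\subseteq\dots\subseteq U_r$ of $S_1$ with $\dim U_i=u_i$, and linear forms $x_i\notin U_i$ for $i<r$.
We call
$$(U_1,\;x_1U_2,\;x_1x_2U_3,\;\dots,\;x_1\cdots x_{r-1}U_r)$$
a \emph{critical ideal of type $(u_1,\dots,u_r)$}.
Adding $x_1$ to this ideal gives $(U_1,x_1)$, while its colon by $x_1$ is $(U_2,x_2U_3,\dots)$.
By induction the quotient of $S$ has Hilbert series
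\begin{equation}\label{E:crit}
\sum_{i=1}^{r-1}\frac{t^{i-1}}{(1-t)^{n-u_i-1}}+\frac{t^{r-1}}{(1-t)^{n-u_r}}.
\end{equation}
The choice $U_i=\langle z_1,\dots,z_{u_i}\rangle$, $x_i=z_{u_i+1}$ gives a lex ideal.

The following lemma is a case of a theorem of Murai and Hibi \cite[Theorem 1.1]{MH}, from whom we borrow the word critical.
We include the short proof.

\begin{lemma}\label{L:rigid}
Suppose that $u_{i+1}\ge u_i+2$ for all $i<r$, and that the Hilbert series of $S/X$ agrees with (\ref{E:crit}) through degree $r+1$.
Then $X$ agrees through degree $r+1$ with a critical ideal of type $(u_1,\dots,u_r)$.
\end{lemma}

\begin{proof}
By Theorem \ref{T:MG} we may assume that $S/X$ has Hilbert series (\ref{E:crit}).
Then $U_1:=X_1$ has dimension $u_1$.
If $r=1$ then $X=(U_1)$.
Otherwise $X/(U_1)$ has height one in the polynomial ring $S/(U_1)$, and $S/X$ has multiplicity one.
So the greatest common divisor of the elements of $X/(U_1)$ is a linear form $x_1$.
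Thus $X=(U_1)+x_1X'$ with $X'\supseteq(U_1)$.
The Hilbert series of $S/X'$ is that of type $(u_2,\dots,u_r)$, and we finish by induction.
\end{proof}

This already gives new restrictions in the first dimension not covered by \cite{GMN}.

\begin{prop}\label{P:seven}
For each $d\ge8$ the vector $(1,4,8,11,16,\dots,16,11,2,1,0)$, with $d-7$ entries equal to $16$, satisfies all of the numerical conditions in section \ref{S:Known} but is not the $h$-vector of a homology $(d-1)$-ball.
\end{prop}

\begin{proof}
Here $G^{[0]}$ is $(1,3,6)$ followed by zeros.
Every other $G^{[s]}$ begins with one of
$$(1,4,7,9,5),\quad(1,4,8,10,14),\quad(1,4,8,11,15),\quad(1,4,8,11,16),$$
and from there on is non-negative and non-increasing.
These are all $M$-vectors.
So is $(1,3,4,3)$, which verifies (\ref{E:GMN}) with $m=0$.

Suppose that a ball exists and apply Theorem \ref{T:split} with $r=3$.
The ring $S$ has four variables and the Hilbert function of $S/J$ begins $1,3,6$.
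So $J_2=yS_1$ for some linear form $y$.
The Hilbert function of $S/(P,\ell)$ begins $1,n_1,n_2,n_3,5$, where $1+n_1+n_2+n_3=11$.
Macaulay's inequalities give $n_3\ge4$ and $n_2\ge3$.
They also give $n_1\ge3$, as otherwise the sum is at most ten.
Hence the Hilbert function of $S/P$ begins $1,4,7,11$.
By Lemma \ref{L:rigid}, $P_2=xV$ with $x$ linear and $\dim V=3$.
The space $yS_1\cap xV$ has dimension three if $x$ and $y$ are proportional, and dimension at most one otherwise.
Therefore $h_{d-2}=4-\dim(yS_1\cap xV)\ne2$, a contradiction.
\end{proof}

\subsection{Encoding a Congruence}\label{S:encode}

Fix $d\ge12$ and integers $0\le\alpha<\beta$, $\gamma\ge1$.
The notation $O(\cdot)$ refers to bounds in absolute value whose implied constants are absolute.
Let $C$ be a fixed integer that is large compared with these constants, and put
$$\tau=C\gamma^3,\quad K=\tau^2,\quad R=\tau^3,\quad \Lambda=K^2\beta,\quad M=K\Lambda,\quad W=M^3,\quad Z=W^2.$$
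We will use the relations
$$K\gamma^3=R/C,\qquad R\le K^2/C,\qquad \Lambda^3\le W,\qquad (M\gamma)^2\le W$$
without comment.
Define
\begin{gather*}
A_2=R+\Lambda-K,\qquad A_3=W(M+1)+R,\\
B_2=R+K\gamma+\gamma^2,\qquad B_3=W,\qquad B_4=W+2WR,
\end{gather*}
all of which are less than $Z$, and
\begin{align*}
w_2&=2R+\Lambda,\\
w_3&=W(M+2)-\binom{R+\Lambda+1}{2}-\binom{R+1}{2}-K^2\alpha,\\
w_4&=WR-\binom{W(M+1)}{2}-\binom{W}{2}.
\end{align*}
Let $n=4Z$.
We define three sequences for $0\le j\le6$.
\begin{itemize}
\item For $j\le4$, $g_j$ is the coefficient of $t^j$ in (\ref{E:crit}) for the type $(Z,Z+A_2,Z+A_3)$, and $g_5=g_6=0$.
\item $q_j$ is the coefficient of $t^j$ in (\ref{E:crit}) for the type $(Z,Z+B_2,Z+B_3,Z+B_4)$.
\item For $j\le4$, $c_j$ is the coefficient of $t^j$ in $(1-w_2t^2-w_3t^3-w_4t^4)/(1-t)^{2Z}$, and $c_5=c_6=0$.
\end{itemize}
The vector $h(\alpha,\beta,\gamma)=(h_0,\dots,h_d)$ is given by
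\begin{equation}\label{E:h}
h_j=g_j+q_j-c_j,\quad h_{d-j}=q_j-c_j\quad(0\le j\le6),\qquad h_j=q_6\quad(6\le j\le d-6).
\end{equation}
Its entries are polynomials in $\alpha,\beta,\gamma$, and $h_1=n$.

To compare Hilbert functions it is convenient to clear denominators.
For an ideal $X$ of a polynomial ring $T$ in $N$ variables, define $\nu_j(X)$ by
$$\sum_j\nu_j(X)t^j=(1-t)^N\sum_j(\dim X_j)t^j.$$
Then $\nu_j(X+X')=\nu_j(X)+\nu_j(X')-\nu_j(X\cap X')$, and multiplying $X$ by a non-zero linear form shifts the index by one.
The unit ideal has $\nu_0=1$ and all other $\nu_j$ zero.
If $X$ is proper and has $\mu$ minimal generators of degree two, then
\begin{equation}\label{E:mu}
\nu_0(X)=0,\qquad\nu_1(X)=\dim X_1,\qquad \nu_2(X)=\mu-\binom{\dim X_1}{2}.
\end{equation}
By (\ref{E:crit}), a critical ideal of type $(0,a,a')$ has
\begin{equation}\label{E:nu}
\nu_2=a,\qquad \nu_3=a'-\binom{a+1}{2},\qquad \nu_4=\binom{a+1}{3}-\binom{a'}{2}.
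\end{equation}

\begin{thm}\label{T:nec}
If $h(\alpha,\beta,\gamma)$ is the $h$-vector of a homology $(d-1)$-ball, then (\ref{E:cong}) has a solution.
\end{thm}

\begin{proof}
Since $h_5=h_{d-5}$, we may take $J,P,\ell$ from Theorem \ref{T:split} with $r=5$.
Then $\dim(S/J)_j=g_j$ for $j\le6$, and $\dim(S/P)_j=q_j$ for $j=5,6$.

\medskip
CLAIM 1: $\dim(S/P)_j=q_j$ for all $j\le6$.

In $k[z_1,\dots,z_{n-1}]$, let $E$ be the lex ideal whose quotient has the Hilbert function of $S/(P,\ell)$.
Let $E^*$ be the lex critical ideal of type $(Z,Z+B_2,Z+B_3,Z+B_4)$ in the same ring.
Through degree six, the Hilbert functions of the two quotients are the first differences of $\dim(S/P)_j$ and of $q_j$.
Hence $E_6=E^*_6$.
The variable $z_{n-1}$ divides no generator of $E^*$, so multiplying by $z_{n-1}^{6-j}$ shows that $E_j\subseteq E^*_j$ for $j\le6$.
Both Hilbert functions have sum $q_6$ over these degrees.
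So all of the inclusions are equalities, which proves the claim.

\medskip
It follows that $\dim(S/(J+P))_j=g_j+q_j-h_j=c_j$ for $j\le4$.
From now on only these degrees matter.
By Lemma \ref{L:rigid} we may therefore assume that
$$J=(U_1,xU_2,xx'U_3),\qquad P=(V_1,yV_2,yy'V_3,yy'y''V_4),$$
where $\dim U_1=\dim V_1=Z$, $\dim U_i=Z+A_i$ and $\dim V_i=Z+B_i$.

Pass to $T:=S/(U_1+V_1)$, a polynomial ring in $c_1=2Z$ variables.
We keep the same letters for the images of the subspaces and linear forms.
Let $a_i\le A_i$ and $b_i\le B_i$ be the dimensions of $U_i$ and $V_i$ in $T$, and put
$$J':=(U_2,x'U_3),\qquad P':=(V_2,y'V_3),\qquad D:=xJ'+yP'.$$
If $x'\in U_2$ we replace $U_3$ by $U_2$, and if $y'\in V_2$ we replace $V_3$ by $V_2$.
This does not change $J'$ or $P'$.
The ideal $D$ is the image of $J+P$ with the $2WR$ quartic generators of $P$ left out.
Consequently
\begin{equation}\label{E:target}
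\nu_2(D)=w_2,\qquad\nu_3(D)=w_3,\qquad\nu_4(D)=w_4+O(WR).
\end{equation}

CLAIM 2: The forms $x$ and $y$ are linearly independent in $T$.

If one of them is zero, then $\nu_2(D)\le\max\{A_2,B_2\}<w_2$.
If they are non-zero and proportional, then $D=x(J'+P')$.
The ideal $J'+P'$ then has $w_2$ linear generators and at most $A_3+B_3$ quadratic ones, so (\ref{E:mu}) gives
$$w_3\le W(M+2)+R-\binom{2R+\Lambda}{2}.$$
This simplifies to $R(R+\Lambda)\le 3R+\Lambda+K^2\alpha$.
As $K^2\alpha<\Lambda$, the inequality is false, and the claim follows.

\medskip
By Claim 2 and unique factorization,
$$xJ'\cap yP'=xyX,\quad\text{where}\quad X:=J''\cap P'',\quad J'':=(J':y),\quad P'':=(P':x).$$
Write $\kappa_j=\nu_j(X)$, and note that $\kappa_0\in\{0,1\}$ and $\kappa_1\ge0$.
Then
$$\nu_j(D)=\nu_j(xJ')+\nu_j(yP')-\kappa_{j-2},$$
and the first two terms on the right are given by (\ref{E:nu}).
Define integers $u,p,p'$ by
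$$b_2=R+u,\qquad a_3=W(M+1)-p,\qquad b_3=W-p'.$$
The first equation of (\ref{E:target}) says that $a_2=R+\Lambda-u+\kappa_0$.
From $a_2\le A_2$ and $b_2\le B_2$ we get
\begin{equation}\label{E:range}
K\le u\le K\gamma+\gamma^2.
\end{equation}
In particular $a_2=\Lambda+O(R)$ and $b_2=O(R)$.
Using the identity
\begin{equation}\label{E:square}
\binom{R+\Lambda-u+1}{2}+\binom{R+u+1}{2}=\binom{R+\Lambda+1}{2}+\binom{R+1}{2}+u^2-\Lambda u,
\end{equation}
the second equation of (\ref{E:target}) becomes
\begin{equation}\label{E:three}
p+p'+\kappa_1=K^2\alpha-u^2+\Lambda u-\kappa_0\Lambda+O(R).
\end{equation}
The right side is $O(M\gamma)$, while $p\ge-R$, $p'\ge0$ and $\kappa_1\ge0$.
So each of $p,p',\kappa_1$ is $O(M\gamma)$.
In particular $a_3>a_2$ and $b_3>b_2$, so that $x'\notin U_2$ and $y'\notin V_2$.
The terms $p^2$, $p'^2$, $a_2^3$ and $b_2^3$ are all $O(W)$, so the third equation of (\ref{E:target}) becomes
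\begin{equation}\label{E:four}
\kappa_2=W(M+1)p+Wp'+O(WR).
\end{equation}

CLAIM 3: There are $s\in\Z$ and $\varepsilon\in\{0,1\}$ such that
$$\kappa_2+W\kappa_1=sWM+\varepsilon W\Lambda+O(WR).$$

In the polynomial ring $T/(U_2)$ the ideal $J'$ is the non-zero form $x'$ times the prime ideal $(U_3)$.
So $J''=T$ if $y\in U_2$, and $J''=(U_3)$ if $y$ is a non-zero multiple of $x'$ modulo $U_2$.
In the remaining cases $J''=(U_2,x')$ if $y\in U_3$, and $J''=J'$ if not.
In the same way $P''$ is one of $T$, $(V_3)$, $(V_2,y')$, $P'$.

If $J''=P''=T$ then $\kappa_1=\kappa_2=0$ and there is nothing to prove.
Otherwise $X$ is proper.
Let $\mu$ be its number of minimal quadratic generators.
By (\ref{E:mu}), $\kappa_1=\dim X_1$ and $\kappa_2=\mu+O(W)$.

Suppose that $J''=T$, so that $X=P''$.
The bound $\kappa_1=O(M\gamma)$ excludes $X=(V_3)$.
Hence $\kappa_1\le b_2+1=O(R)$ and $\mu\le b_3\le W$, and the claim holds with $s=\varepsilon=0$.

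Suppose that $P''=T$, so that $X=J''$.
The same bound excludes $X=(U_3)$.
Hence $\kappa_1=\Lambda+O(R)$, and $\mu$ is either $0$ or $a_3-a_2=WM+O(W)$.
The claim holds with $\varepsilon=1$.

Now suppose that both ideals are proper, and put $U=J''_1$ and $V=P''_1$.
Then $\kappa_1=\dim(U\cap V)$.
We count the quadratic generators of $X$ using the chain
$$(U)\cap(V)\ \subseteq\ J''\cap(V)\ \subseteq\ X,$$
whose terms all have the same linear part.
The first ideal has $(\dim U-\kappa_1)(\dim V-\kappa_1)$ quadratic generators.
The quotient of the third by the second embeds in $P''/(V)$, so it has dimension at most $W$ in degree two.
The quotient of the second by the first is isomorphic to the kernel of $J''/(U)\to T/(U+V)$.
This is zero unless $J''=J'$, in which case $U=U_2$ and $(J''/(U))_2=x'\cdot(U_3/U_2)$.
If $x'\in U+V$, the kernel in degree two is this whole space, of dimension $WM+O(W)$.
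If $x'\notin U+V$, it has dimension at most $\dim V\le W$.
Altogether, for some $s_0\in\{0,1\}$,
$$\kappa_2=(\dim U-\kappa_1)(\dim V-\kappa_1)+s_0WM+O(W).$$
There are three cases.
\begin{enumerate}
\item $\dim V\le b_2+1$.
Then $\kappa_1$ and $\dim V-\kappa_1$ are $O(R)$, and $\dim U-\kappa_1$ is either $O(W)$ or $WM+O(W)$.
The claim holds with $\varepsilon=0$.
\item $V=V_3$ and $\dim U\le a_2+1$.
Then $\dim V-\kappa_1=W+O(M\gamma)$ and $\dim U=\Lambda+O(R)$.
So
$$\kappa_2+W\kappa_1=W\dim U+s_0WM+O(W),$$
and the claim holds with $\varepsilon=1$.
\item $V=V_3$ and $U=U_3$.
Then $\kappa_2\ge W^2M/2$.
But (\ref{E:four}) gives $\kappa_2=O(WM^2\gamma)$, so this case does not occur.
\end{enumerate}
This proves Claim 3.

\medskip
Substituting (\ref{E:four}) into Claim 3 and dividing by $W$ gives
$$p+p'+\kappa_1=M\xi+\varepsilon\Lambda+O(R),\qquad\text{where }\xi:=s-p.$$
Put $\eta:=u-K\xi-\kappa_0-\varepsilon$.
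Comparing with (\ref{E:three}) and using $M=K\Lambda$, we obtain
\begin{equation}\label{E:final}
u^2=K^2\alpha+\Lambda\eta+O(R).
\end{equation}
By (\ref{E:range}) this forces $\eta=O(\gamma^2)$, and so $u=K\xi+O(\gamma^2)$.
As $K=C^2\gamma^6$, a second use of (\ref{E:range}) shows that $1\le\xi\le\gamma$.
Also $u^2=K^2\xi^2+O(K\gamma^3)$, so (\ref{E:final}) reads
$$K^2(\xi^2-\alpha-\beta\eta)=O(R).$$
Since $R\le K^2/C$, the integer $\xi^2-\alpha-\beta\eta$ is zero.
\end{proof}

\section{Constructing the Balls}\label{S:Const}

We now describe a general construction and use it to prove the converse of Theorem \ref{T:nec}.
It is based on the correspondence between monomials and facets of cyclic polytopes of Billera and Lee \cite{BL1} and Kalai \cite{Kalai}.
Like the construction of Kolins \cite{Kolins}, it combines two balls obtained from this correspondence.
There are two differences.
Pairs of vertices may move in both directions from their initial position, and neither ball has to lie in the boundary of the other.

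Let $d\ge2$ and $p=\lfloor d/2\rfloor$.
Take variables $Y_i$ for all non-zero integers $i$, and set $Y_0=1$.
A monomial of degree at most $p$ has a unique expression $m=Y_{e_1}\cdots Y_{e_p}$ with $e_1\le\dots\le e_p$.
If $m'=Y_{e'_1}\cdots Y_{e'_p}$ is written in the same way, put $m\preceq m'$ when each $e_j$ lies weakly between $0$ and $e'_j$.
A finite non-empty set of such monomials is \emph{centered} if it is closed downward under $\preceq$.

\begin{thm}\label{T:const}
Let $L$ and $Q$ be centered sets.
For $m\in Q$ let $\iota(m)=\deg m+1$ if $m\in L$, and $\iota(m)=\deg m$ otherwise.
Then there is a PL $(d-1)$-ball $\Delta$ with
$$h(\Delta,t)=\sum_{m\in L}t^{\deg m}+\sum_{m\in Q}\frac{t^{\iota(m)}-t^{d+1-\iota(m)}}{1-t}.$$
\end{thm}

For $m=Y_{e_1}\cdots Y_{e_p}$ define
\begin{align*}
F(m)&:=\bigcup_{j=1}^p\{e_j+2j-1,\,e_j+2j\},\\
r(m)&:=\{e_j+2j:e_j>0\}\cup\{e_j+2j-1:e_j<0\}.
\end{align*}
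When $d$ is odd we add one fixed extra vertex to every $F(m)$.
Thus $|F(m)|=d$ and $|r(m)|=\deg m$.

\begin{lemma}\label{L:facets}
The sets $F(m)$ are distinct and have the following properties.
\begin{enumerate}
\item[(a)] If $r(m)\subseteq F(m')$ then $m\preceq m'$.
\item[(b)] If $v\in r(m)$ then $F(m)\setminus\{v\}\subseteq F(m')$ for some $m'\prec m$.
\item[(c)] A set of size $d-1$ lies in at most two of the $F(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite set of integers splits into consecutive pairs in at most one way, so the $F(m)$ are distinct.

(a) Suppose that $e_j>0$.
The integers $e_i+2i$ with $i\ge j$ belong to $r(m)$, and no two are consecutive.
They therefore lie in distinct pairs of $F(m')$.
So $e_j+2j$ lies in one of the first $j$ pairs, which gives $e_j\le e'_j$.
The case $e_j<0$ is symmetric.

(b) By symmetry assume that $v=e_j+2j$ with $e_j>0$.
Obtain $m'$ by subtracting one from every $e_i$ with $i\le j$ and $e_i=e_j$.

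(c) Every maximal run of consecutive integers in $F(m)$ has even length.
Deleting an integer leaves exactly one run of odd length, and this can only be repaired by adding one of its two neighbors.
Deleting the extra vertex leaves a set that determines $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:const}]
Let $\Delta_0$ be the complex with facets $F(m)$ for $m\in L$.
By (a) and (b), any linear extension of $\preceq$ is a shelling order with restriction faces $r(m)$.
So $h(\Delta_0,t)=\sum_{m\in L}t^{\deg m}$.
By (c) each new facet is attached along part of the current boundary.
As $|r(m)|<d$ for every $m$, the complex $\Delta_0$ is a PL ball \cite{DK}.

Let $o$ be a new vertex.
For $m\in Q$ put $\sigma(m)=F(m)\cup\{o\}$.
Let $\rho(m)=r(m)\cup\{o\}$ if $m\in L$, and $\rho(m)=r(m)$ otherwise.
Then $|\rho(m)|=\iota(m)$, and $1\le\iota(m)\le d$ because $1\in L$.
List $Q$ as $m_1,m_2,\dots$ in a linear extension of $\preceq$.
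Let the set of facets of $\Delta_i$ be the symmetric difference of the set of facets of $\Delta_{i-1}$ and the set of $d$-subsets of $\sigma(m_i)$.
By (\ref{E:flip}) it suffices to show that this step is a bistellar flip with $\sigma=\sigma(m)$ and $\rho=\rho(m)$, where $m=m_i$.

First we check that $\rho\notin\Delta_{i-1}$.
Each face of $\Delta_{i-1}$ lies in some $\sigma(m_j)$ with $j<i$, or in some $F(m')$ with $m'\in L$.
By (a), $\rho$ lies in no set of the first kind.
If $\rho\subseteq F(m')$ with $m'\in L$, then $m\preceq m'$ by (a).
So $m\in L$ and $o\in\rho$, which contradicts $o\notin F(m')$.

Next we check that $\sigma\setminus\{v\}$ is a facet of $\Delta_{i-1}$ for each $v\in\rho$.
If $v=o$ then $m\in L$, so $\sigma\setminus\{v\}=F(m)$ is a facet of $\Delta_0$.
It lies in no earlier $\sigma(m_j)$, so it is still present.
If $v\in r(m)$ then $\sigma\setminus\{v\}$ contains $o$ and is not in $\Delta_0$.
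By (b) and (c) it lies in exactly one earlier $\sigma(m_j)$, so it is present in $\Delta_{i-1}$.
\end{proof}

We return to the notation of section \ref{S:encode}, with $d\ge12$.

\begin{thm}\label{T:suff}
If (\ref{E:cong}) has a solution, then $h(\alpha,\beta,\gamma)$ is the $h$-vector of a PL $(d-1)$-ball.
\end{thm}

\begin{proof}
We first find monomial ideals $J$ and $P$ with the required Hilbert functions.
Let $\xi$ be a solution and write $\xi^2=\alpha+\beta\eta$, so that $0\le\eta\le\gamma^2$.
Put $u=K\xi+\eta$ and $\delta=u^2-K^2\xi^2$.
Then $u$ satisfies (\ref{E:range}), $0\le\delta\le3R/C$, and
$$u^2-\Lambda u=K^2\alpha+\delta-M\xi.$$
Set
$$a_2=R+\Lambda-u,\quad b_2=R+u,\quad a_3=W(M+1)+\xi,\quad b_3=W-(M+1)\xi+\delta.$$
By (\ref{E:square}),
\begin{equation}\label{E:w23}
w_2=a_2+b_2,\qquad w_3=a_3+b_3-\binom{a_2+1}{2}-\binom{b_2+1}{2}.
\end{equation}
Define an integer $e$ by
\begin{equation}\label{E:w4}
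w_4=\binom{a_2+1}{3}+\binom{b_2+1}{3}-\binom{a_3}{2}-\binom{b_3}{2}-a_2b_2+e.
\end{equation}
When $\binom{a_3}{2}+\binom{b_3}{2}$ is expanded, the terms $\pm W(M+1)\xi$ cancel.
We find that $e=WR+W\delta+O(W)$, and so $0<e\le2WR$.
Put $b_4=b_3+e$ and $a_1=b_1=A_1=B_1=0$.
The sequences $a_i$ and $b_i$ are increasing and less than $Z$, and
$$0\le A_2-a_2\le A_3-a_3<Z,\qquad 0\le B_2-b_2\le B_3-b_3\le B_4-b_4<Z.$$

In $S=k[z_1,\dots,z_{4Z}]$ define
\begin{align*}
U_i&=\langle z_j: j\le Z+a_i\ \text{ or }\ j>4Z-(A_i-a_i)\rangle, & x_i&=z_{Z+a_i+1},\\
V_i&=\langle z_j: j>3Z-b_i\ \text{ or }\ j\le B_i-b_i\rangle, & y_i&=z_{3Z-b_i},
\end{align*}
and let
$$J=(U_1,x_1U_2,x_1x_2U_3),\qquad P=(V_1,y_1V_2,y_1y_2V_3,y_1y_2y_3V_4).$$
These are critical ideals of the types used to define $g_j$ and $q_j$.
Their images in $S/(U_1+V_1)=k[z_{Z+1},\dots,z_{3Z}]$ are critical ideals of types $(0,a_2,a_3)$ and $(0,b_2,b_3,b_4)$.
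The $e$ quartic generators of the second image add $e$ to the value of $\nu_4$ in (\ref{E:nu}).
The two images are generated in disjoint sets of variables, so their intersection is their product.
This product begins in degree four, where it has dimension $a_2b_2$.
By (\ref{E:w23}) and (\ref{E:w4}), the sum of the two images has $\nu_j=w_j$ for $j=2,3,4$.
Hence $\dim(S/(J+P))_j=c_j$ for $j\le4$.

Say that a variable $z_j$ \emph{moves outward} if $j\le2Z$ and its index decreases, or if $j>2Z$ and its index increases.
The variables of each $U_i$, and those of each $V_i$, are closed under outward moves.
Moving $x_i$ outward gives a variable of $U_i$, and moving $y_i$ outward gives a variable of $V_i$.
Therefore a monomial of $J$, or of $P$, stays in that ideal when one of its factors moves outward.

The variable $z_Z$ belongs to $J$ and divides no generator of $P$.
Rename the other variables, in order, as $Y_{-(2Z-1)},\dots,Y_{-1},Y_1,\dots,Y_{2Z}$.
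Among the monomials in these variables, let $L$ consist of those of degree at most four that are not in $J$, and let $Q$ consist of those of degree at most six that are not in $P$.
By the previous paragraph, and since $\lfloor d/2\rfloor\ge6$, both sets are centered.

For $j\le6$, the set $L$ has $g_j$ elements of degree $j$ and $L\cap Q$ has $c_j$ elements of degree $j$.
Multiplying by powers of $z_Z$ shows that $Q$ has $q_j$ elements of degree at most $j$.
So exactly $q_j-c_j$ elements of $Q$ have $\iota(m)\le j$.
Every $m\in Q$ has $\iota(m)\le6$ and contributes $t^{\iota(m)}+\dots+t^{d-\iota(m)}$ in Theorem \ref{T:const}.
The resulting ball therefore has the $h$-vector (\ref{E:h}).
\end{proof}

\section{Consequences}\label{S:Sum}

Combining the obstruction with the construction gives our main result.

\begin{thm}\label{T:main}
Fix $d\ge12$.
For integers $0\le\alpha<\beta$ and $\gamma\ge1$ the following are equivalent.
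\begin{enumerate}
\item $h(\alpha,\beta,\gamma)$ is the $h$-vector of a PL $(d-1)$-ball.
\item $h(\alpha,\beta,\gamma)$ is the $h$-vector of a homology $(d-1)$-ball.
\item There is an integer $\xi$ with $1\le\xi\le\gamma$ and $\xi^2\equiv\alpha\pmod\beta$.
\end{enumerate}
Consequently it is NP-hard to decide whether an integer vector is the $f$-vector of a triangulated $(d-1)$-ball.
The same holds for PL balls and for homology balls.
\end{thm}

\begin{proof}
Every PL ball is a triangulated ball and every triangulated ball is a homology ball, so the first statement implies the second.
The other two implications are Theorems \ref{T:nec} and \ref{T:suff}.
The entries of $h(\alpha,\beta,\gamma)$ and of the corresponding $f$-vector are fixed polynomials in $\alpha,\beta,\gamma$, so they can be computed in polynomial time.
Now apply Theorem \ref{T:MA}.
\end{proof}

The conditions in the $g$-theorem can be tested in polynomial time, as can the Billera-Lee conditions and the sufficient conditions of \cite{Kolins}.
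So can (\ref{E:GMN}), because each of its inequalities is monotone in $m$ and binary search applies.
Unless $\mathrm{P}=\mathrm{NP}$, Theorem \ref{T:main} shows that no list of conditions that can be tested in polynomial time characterizes the $f$-vectors of balls in any one dimension greater than ten.

The recognition problem is thus polynomial through dimension six and NP-hard from dimension eleven on.
Our reduction does not reach the four dimensions in between.
It needs equations in degrees two, three and four, and then two more degrees to determine $P$, all in the first half of the $h$-vector.
Proposition \ref{P:seven} shows that any characterization in dimensions seven through ten must involve new conditions.
We do not know whether an efficient one exists there.
We also leave open whether the problem belongs to NP, and whether it remains NP-hard for shellable balls or for regular triangulations.

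\end{document}
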